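\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{dsfont}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Char}{\mathsf{Char}}
\newcommand{\Wild}{\mathsf{Wild}}
\newcommand{\Tame}{\mathsf{Tame}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Hyp}{\mathcal{H}yp_\psi}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
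\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ZB}{\mathbf{Z}}
\newcommand{\one}{\mathds{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hypergeometric sheaves with finite monodromy\\ in arbitrary positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every positive characteristic, we list all irreducible hypergeometric sheaves of type $(D,M)$, with $D>M$ and $D\geq 29$, which have finite geometric monodromy group and are not Kummer induced. They form four explicit families. Up to twisting and Kummer induction, this classifies the wild hypergeometric sheaves with finite monodromy apart from finitely many exceptions in all characteristics together. It extends a theorem of Lee, which treats the extraspecial normalizers in characteristic $2$, to all finite groups and all primes.
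\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$. Harbater's proof \cite{Har} of Abhyankar's conjecture \cite{Ab} describes the Galois groups of the finite \'etale covers of $\Gm/\overline{\FF_p}$, without exhibiting the covers. Many explicit examples come from Katz's hypergeometric sheaves, and one would like a list of all such sheaves with finite geometric monodromy group. For sheaves of type $(D,D)$ the problem reduces to the theorem of Beukers and Heckman \cite{BH}; see \cite[Section 8.17]{ESDE}. This paper concerns the wild case, that of type $(D,M)$ with $D>M$.

Katz and Tiep \cite{KT-Mon,KT-Book} found which groups can occur for a primitive sheaf. Outside a finite list, they are the extraspecial normalizers and the groups attached to alternating, linear, symplectic and unitary groups. Sheaves realizing these groups were constructed in \cite{KT-Mon,KT-Weil,KT-SpU,KT-Book}, and sporadic examples in \cite{KRLT-Spor}. Finding \emph{all} sheaves with a given group is a further problem, because the local monodromies at $0$ and $\infty$ have to be matched. It was solved for extraspecial normalizers in odd characteristic, small ranks aside, in \cite[Theorem 9.19]{KT-Mon}. Lee solved it for the groups with composition factor $\PSL_n(q)$, $n\geq3$, in \cite{Lee-GL}, and for extraspecial normalizers in characteristic $2$ in \cite[Theorem 5.7]{Lee}. Katz, Rojas-Le\'on and Tiep \cite{KRLT-Kl} classified the primitive Kloosterman sheaves (the case $M=0$) of rank at least $11$ with finite monodromy. As far as we know, no classification was available for general $M$, and in particular none for the symplectic and unitary groups.

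Our main result, Theorem \ref{main}, gives the classification for every $p$ and every $M$, with no assumption on the group. A sheaf of rank at least $29$ which is not Kummer induced has finite monodromy if and only if it lies in one of four explicit families. The families themselves are essentially known; what is new is that there is nothing else. Corollary \ref{finite} shows that the smaller ranks contribute only finitely many further sheaves, which we do not enumerate. For subgroups of the normalizer of an extraspecial $p$-group we need no bound on the rank (Theorem \ref{clifford}). This recovers the list of \cite{Lee} without assuming that the monodromy group contains the extraspecial group. Theorem \ref{main} relies on the classification of finite simple groups through \cite{KT-Mon}, while Theorem \ref{clifford} does not.

We treat the extraspecial, symplectic and unitary cases together, inside the normalizer of an extraspecial group. Proposition \ref{tori} describes the abelian $p'$-subgroups which act without multiplicities, and so gives the local monodromy at $0$. Proposition \ref{infty} is the central step. It identifies the tame part at $\infty$ with a smaller representation of the same kind, to which Proposition \ref{tori} applies again. This leaves a short list of candidates (Proposition \ref{candidates}), which we settle in Section 5 by Kubert's $V$-test. The overall plan is that of \cite{Lee-GL,Lee}. The device of passing from one constituent of a Weil representation to the others is due to Katz and Tiep \cite{KT-Mon}. Other borrowed ideas are credited where they are used.

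\section{Preliminaries}

We fix $\ell\neq p$ and identify $\overline{\mathbb{Q}_\ell}$ with $\CC$. Put $\pi=\pi_1^{et}(\Gm/\overline{\FF_p})$. For $x\in\{0,\infty\}$ let $I(x)\rhd P(x)$ be an inertia group and its wild subgroup. Choose $\gamma_0\in I(0)$ and $\gamma_\infty\in I(\infty)$, of pro-order prime to $p$, which map to the same topological generator of the tame quotient of $\pi$. For a representation of $\pi$, the images of $\gamma_0$, $\gamma_\infty$ and $P(\infty)$ are written $g_0$, $g_\infty$ and $Q$.

We identify the multiplicative characters with the elements of $\XX=\ZZ_{(p)}/\ZZ$, in such a way that $\gamma_0$ acts on the Kummer sheaf $\cL_\alpha$ by $e^{2\pi i\alpha}$. Let $\XX_A$ be the $A$-torsion subgroup of $\XX$. A \emph{divisor} is a finite formal $\ZZ$-linear combination of points of $\XX$. For $A\geq1$ and $\alpha\in\XX$, let $[A,\alpha]$ be the sum of the points $x$ with $Ax=\alpha$, and put $[A]=[A,0]$. Thus $[1,\alpha]$ is the point $\alpha$, and the degree of $[A,\alpha]$ is the $p'$-part of $A$.

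Let $\Delta=\Delta^+-\Delta^-$, where $\Delta^+$ and $\Delta^-$ are effective, disjoint and of degrees $D>M$. We write $\cH(\Delta)$ for the hypergeometric sheaf with upstairs characters $\Delta^+$ and downstairs characters $\Delta^-$, and put $W=D-M$. In this paper a \emph{hypergeometric sheaf} is a sheaf $\cH(\Delta)$, and we do not distinguish it from its multiplicative translates. A \emph{twist} is a tensor product with a Kummer sheaf; twisting translates $\Delta$. We use the following facts.

\begin{enumerate}[label=(H\arabic*)]
\item $\cH(\Delta)$ is lisse and irreducible of rank $D$ on $\Gm$. It is tame at $0$, and $\Delta^+$ gives the eigenvalues of $g_0$. Its restriction to $I(\infty)$ is $\Tame\oplus\Wild$, where $\Delta^-$ gives the eigenvalues of $g_\infty$ on $\Tame$, and $\Wild$ is irreducible of dimension $W$ with all slopes $1/W$. If the monodromy is finite, then all coefficients of $\Delta$ lie in $\{0,\pm1\}$ \cite[8.4.2]{ESDE}.
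\item An irreducible lisse sheaf on $\Gm$ with finite monodromy, tame at $0$ and of Swan conductor $1$ at $\infty$, is hypergeometric \cite[8.5.3]{ESDE}.
\item Write $W=p^eW_0$ with $p\nmid W_0$. Then $\Wild|_Q$ is the sum of $W_0$ pairwise nonisomorphic irreducible modules of dimension $p^e$, which $g_\infty$ permutes cyclically. If $e>0$, the spectrum of $g_\infty^{W_0}$ on each of them is a scalar multiple of $\mu_{p^e+1}\setminus\{1\}$ \cite[Proposition 4.10]{KT-Mon}, \cite[Proposition 5.9]{KRLT-Spor}.
\item For $p\nmid k$, the direct image of $\cH(\Delta)$ under $x\mapsto x^k$ is hypergeometric. Its divisor is obtained by replacing each point $\alpha$ of $\Delta$ by $[k,\alpha]$ \cite[8.9.1]{ESDE}.
\end{enumerate}

A sheaf obtained as in (H4) with $k>1$ is called \emph{Kummer induced}. Neither twisting nor Kummer induction affects the finiteness of the monodromy.

\begin{dfn}
A divisor, or the corresponding sheaf, is \emph{standard} if the divisor is a translate of one of the following.
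\begin{enumerate}[label=(\alph*)]
\item $\pm([A,\alpha]+[B,\beta]-[A+B,\alpha+\beta])$, where $A,B\geq1$, exactly one of $A,B,A+B$ is divisible by $p$, and $\alpha,\beta\in\XX$. The sign is $+$ exactly when $p\mid A+B$.
\item $[p^a+1]-[1]$, where $a\geq1$.
\item $[A,\alpha]-[B,\beta]$, where $a>b\geq0$, and $b\geq1$ if $p=2$.
\item $[cAB]-[A,\alpha]-[B,\beta]$, where $a,b\geq1$.
\end{enumerate}
In (c) and (d) we have put $c=\gcd(p^a+1,p^b+1)$, $A=(p^a+1)/c$ and $B=(p^b+1)/c$, and $\alpha,\beta$ are arbitrary elements of $\XX_c$.
\end{dfn}

\begin{lem}\label{twist}
Let $\cH$ be hypergeometric with $W\geq2$. Let $\rho:\pi\to\GL_D(\CC)$ have finite image containing no scalar of order $p$, and suppose that $\rho$ and $\cH$ define the same map to $\PGL_D(\CC)$. Then $\rho$ is a twist of $\cH$.
\end{lem}

\begin{proof}
We have $\rho=\cH\otimes\cL$ with $\cL$ of rank one, and $\cL$ has finite order because $\det\cH$ does. The pro-$p$ groups $P(0)$ and $I(\infty)^{(u)}$, $u>1/W$, act by scalars under $\rho$, hence trivially. So $\cL$ is tame at $0$, and its slope at $\infty$ is an integer not exceeding $1/2$.
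\end{proof}

The next lemma is the Euler characteristic argument of \cite[Proposition 1.2]{KRLT-Co}, applied also to permutation representations.

\begin{lem}\label{belyi}
Let $\cH$ be a hypergeometric sheaf with finite monodromy which is not Kummer induced. If $\cH$ is imprimitive, or if $\cH\oplus\one$ is a permutation representation, then $\cH$ is standard of type {\upshape(a)}.
\end{lem}

\begin{proof}
Either $\cH$ or $\cH\oplus\one$ equals $f_*\cF$, where $f:U\to\Gm$ is a connected finite \'etale cover of degree greater than $1$. Hence
\[
-1=\chi_c(U,\cF)=\operatorname{rank}(\cF)\,\chi_c(U)-\sum\nolimits_x\operatorname{Swan}_x(\cF).
\]
The curve $U$ has at least two punctures. If $\chi_c(U)=0$, then $U=\Gm$, $f$ is a Kummer map and $\cF$ is wild, so $\cH=f_*\cF$ is Kummer induced by (H2). Therefore $U=\mathbb{P}^1\setminus\{0,1,\infty\}$ and $\cF$ is tame of rank one. In a suitable coordinate, $f^{\epsilon}$ is a constant multiple of $x^A(1-x)^B$, with $A,B\geq1$ and $\epsilon=\pm1$, and $\cF=\cL_{\epsilon\alpha}(x)\otimes\cL_{\epsilon\beta}(1-x)$.

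Since $f$ is \'etale, $A-(A+B)x$ has no zero on $U$. Thus exactly one of $A,B,A+B$ is divisible by $p$. By Frobenius reciprocity, the three punctures contribute $[A,\alpha]$, $[B,\beta]$ and $[A+B,\alpha+\beta]$ to the tame parts of the local monodromies of $f_*\cF$. The puncture whose ramification index is divisible by $p$ also contributes a wild part, so it lies over $\infty$. This gives the divisor (a), with sign $\epsilon$.
\end{proof}

For primitive sheaves we use the following theorem of Katz and Tiep. It is the case $D\geq29$ of \cite[Theorem 5.2.9]{KT-Book}, which gives condition $(\mathbf{S}+)$, combined with \cite[Lemmas 1.1 and 1.3, Theorems 6.2, 6.4, 6.6, 7.4 and 7.5]{KT-Mon}. The sporadic, non-generic and cross-characteristic cases in those theorems all have dimension at most $28$.

\begin{thm}[Katz--Tiep]\label{KT}
Let $\cH$ be a primitive hypergeometric sheaf of rank $D\geq29$ with finite geometric monodromy group $G$. Then every noncentral normal subgroup of $G$ is irreducible. Either $G$ is an extraspecial normalizer in characteristic $p$, or $S\unlhd G/\ZB(G)\leq\Aut(S)$ for a nonabelian simple group $S$ and one of the following holds, where $q$ is a power of $p$.
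\begin{enumerate}[label={\upshape(\alph*)}]
\item $S=\mathsf{A}_{D+1}$, and the layer of $G$ acts by the deleted permutation module.
\item $G/\ZB(G)\cong\mathsf{S}_{12}$, the module is a basic spin module of dimension $32$, and $g_0$ has order $60$ modulo $\ZB(G)$.
\item $S=\PSL_2(q)$ and $D\leq q+1$.
\item The layer of $G$ is a quotient of $\SL_\nu(q)$ or $\SU_\nu(q)$ with $\nu\geq3$, or of $\Sp_{2\nu}(q)$ with $\nu\geq2$ and $q$ odd, and it acts by an irreducible Weil module.
\end{enumerate}
\end{thm}

Here an \emph{extraspecial normalizer in characteristic $p$} is a finite linear group with a normal subgroup that is either an irreducible extraspecial $p$-group $E$ or, for $p=2$, the product of such an $E$ with the scalar group $\mu_4$.

\section{Multiplicity-free subgroups of extraspecial normalizers}

Let $\Omega=\CC^{p^n}$, let $E<\GL(\Omega)$ be an irreducible extraspecial group of order $p^{1+2n}$, and put $R=\CC^\times E$. Commutators make $N=R/\CC^\times$ a symplectic space over $\FF_p$. Let $\Gamma$ be the normalizer of $R$ in $\GL(\Omega)$. The natural map $\Gamma\to\Sp(N)$, $g\mapsto\bar g$, is surjective with kernel $R$. Nonscalar elements of $R$ have trace $0$.

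The space $\End(\Omega)$ is the direct sum of the lines spanned by the elements of $R$. Hence for $g\in\Gamma$ of finite order, $|\Tr g|^2$ is the sum of the values of the character $r\mapsto grg^{-1}r^{-1}$ of the fixed space $N^g$. This character is trivial if $g$ is a $p'$-element. In particular
\begin{equation}\label{trace}
|\Tr g|^2\in\{0,|N^g|\},\qquad\text{and}\qquad |\Tr g|^2=|N^g|\ \text{ if $g$ is a $p'$-element.}
\end{equation}

Let $X\leq N$ be totally isotropic. Its preimage in $R$ is abelian, and we write $\Omega=\bigoplus_{y\in Y}\Omega_y$ for the decomposition into its eigenspaces. The set $Y$ is an affine space under $N/X^\perp=X^*$. The preimage $R_X$ of $X^\perp$ acts irreducibly on each $\Omega_y$, through a group of the same kind as $R$ with symplectic space $X^\perp/X$. We allow $X=0$ and $X=X^\perp$.

\begin{lem}\label{mixed}
Let $T<\Gamma$ be a finite abelian $p'$-group which stabilizes $X$. Then $T$ has a fixed point on $Y$. Denote any such point by $0$.
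\begin{enumerate}[label={\upshape(\alph*)}]
\item For each $y\in Y$ we have $\Omega_y\cong\Omega_0$ as modules over the stabilizer $T_y$.
\item $\Omega\cong\CC[X^*]\otimes\Omega_0$ as $T$-modules.
\item A nonzero $T$-submodule of the form $\bigoplus_{y\neq0}U_y$, with $U_y\subseteq\Omega_y$, has a constituent in common with $\Omega_0$.
\end{enumerate}
\end{lem}

\begin{proof}
A $p'$-group of affine transformations of an affine space over $\FF_p$ has a fixed point. By Maschke's theorem, $y-0\in N/X^\perp$ lifts to a vector of $N$ fixed by $T_y$. A preimage of this vector in $R$ commutes with $T_y$ and carries $\Omega_0$ to $\Omega_y$. This proves (a). Part (b) follows by comparing traces, and (c) by Frobenius reciprocity.
\end{proof}

For cyclic groups the next statement is essentially \cite[Theorem 8.5]{KT-Mon}. We write $\reg_C$ for the regular representation of a group $C$.

\begin{prop}\label{tori}
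Let $T<\Gamma$ be a finite abelian $p'$-group such that $\Omega|_T$ is multiplicity-free. Then $N=N_1\perp\dots\perp N_t$, where the $N_i$ are irreducible $T$-modules of orders $p^{2a_i}$, and $\bar T=C_1\times\dots\times C_t$, where $C_i\leq\Sp(N_i)$ is cyclic of order $p^{a_i}+1$. Moreover, for some character $\xi$ of $T$,
\[
\Omega|_T\cong\xi\otimes\bigotimes_{i=1}^t(\reg_{C_i}-\one).
\]
\end{prop}

\begin{proof}
By Lemma \ref{mixed}(c), $T$ stabilizes no nonzero totally isotropic subspace. So every irreducible submodule of $N$ is nondegenerate, which gives the orthogonal decomposition. The image of $T$ in $\End(N_i)$ spans a field of order $p^{2a_i}$. The adjoint involution preserves this field and inverts the elements of $T$. It is nontrivial, since otherwise $T$ would act by $\pm1$ and the field would be $\FF_p$. Thus $T$ acts on $N_i$ through the group $C_i$ of elements of norm one, and $\bar T\leq C:=\prod C_i$.

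There is a corresponding factorization $\Omega=\bigotimes\Omega^{(i)}$. By the Schur--Zassenhaus theorem and rescaling, $C_i$ lifts to a cyclic group of the same order acting on $\Omega^{(i)}$. Its nonidentity elements have traces of absolute value $1$, by \eqref{trace}. The multiplicities $m_\chi$ of its characters therefore satisfy $\sum m_\chi^2=p^{a_i}=\sum m_\chi$. So exactly one character is missing and the others occur once. We rescale so that the missing one is $\one$. Modulo scalars, $T$ is a $p'$-subgroup of $N\rtimes C$, so it is conjugate into $C$. This gives the formula for $\Omega|_T$.

Since $|C_i|\geq3$, every character of $C_i$ is a quotient of two nontrivial ones. Hence every character of $C$ is a quotient of two characters which occur in $\Omega$. As $\Omega|_T$ is multiplicity-free, no nontrivial character of $C$ is trivial on $\bar T$. Thus $\bar T=C$.
\end{proof}

We work with a pair of subgroups $Z\leq K\leq\Gamma$ in one of three settings. The last two are the Weil representations, for which we refer to \cite{Ge}.
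\begin{itemize}
\item[(E)] $K=\Gamma$ and $Z=1$.
\item[(S)] $p$ is odd, $p^n>3$, $K\cong\Sp(N)$, and $Z$ is the center of $K$.
\item[(U)] $N=\FF_{q^2}^\nu$ with $\nu\geq2$ and $q^\nu=p^n$, $K\cong\GU_\nu(q)$, and $Z\cong\mu_{q+1}$ is the center of $K$. For $g\in K$ we have
\begin{equation}\label{unitary}
\Tr g=(-1)^\nu(-q)^{\dim_{\FF_{q^2}}N^g}.
\end{equation}
\end{itemize}
Put $c=|Z|$, so that $c=1$, $2$ or $q+1$ respectively. The group $Z$ acts freely on the nonzero vectors of every $Z$-stable subquotient of $N$. For a character $\theta$ of $Z$, let $\Omega(\theta)$ be the corresponding eigenspace. In (S) and (U) we have
\begin{equation}\label{zu}
\Tr(zu)=\Tr(z)\neq0\qquad\text{for $1\neq z\in Z$ and every $p$-element $u\in K$.}
\end{equation}
In (U) this follows from \eqref{unitary}. In (S), take a $u$-stable Lagrangian $X$. Both $z$ and $zu$ fix only the point $0$ of $Y$, and the stabilizer of $X$ in $K$ acts on the line $\Omega_0$ by a quadratic character.

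\begin{lem}\label{sign}
In Lemma \ref{mixed}, suppose that $\Omega_0|_T$ is multiplicity-free. Let $\xi$ be the character obtained by applying Proposition \ref{tori} to $\Omega_0$; if $\dim\Omega_0=1$, this means $t=0$ and $\xi=\Omega_0$. If $T\leq\SL(\Omega)$, then $\xi^2=1$. If $Z\leq T\leq K$ in setting {\upshape(U)}, then $\xi=1$.
\end{lem}

\begin{proof}
By Lemma \ref{mixed}(b), $\Omega|_T$ is the product of $\xi$ and a real representation. If its determinant is trivial, then $\xi^{2p^n}=1$, and so $\xi^2=1$.

In (U), the space $X$ and the summands $N_i$ of $X^\perp/X$ are $Z$-stable, so they are $\FF_{q^2}$-spaces. Let $\nu_i$ be the dimension of $N_i$. Since $Z$ embeds in $C_i$, we have $q+1\mid q^{\nu_i}+1$, so $\nu_i$ is odd. For $g\in T$, formula \eqref{unitary} now gives
\[
\Tr g=|X^g|\prod_i(-1)^{\nu_i}(-q)^{\dim N_i^g}=|X^g|\prod_i\Tr(g\mid\reg_{C_i}-\one)\neq0.
\]
Comparison with Lemma \ref{mixed}(b) shows that $\xi(g)=1$.
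\end{proof}

\section{Local monodromy at $0$ and $\infty$}

\begin{dfn}
A \emph{Weil system} is a homomorphism $\rho:\pi\to K$ with finite image which satisfies the following condition. In setting (E), $\Omega$ is hypergeometric and $\det\rho$ has $p$-power order. In settings (S) and (U), some $\Omega(\theta)$ is hypergeometric and $\Omega$ has no one-dimensional constituent.
\end{dfn}

Fix a Weil system. The groups $T_0=\langle g_0,Z\rangle$ and $T_\infty=\langle g_\infty,Z\rangle$ are abelian $p'$-groups. They lie in $\SL(\Omega)$ in (E), and also in (S), where $K$ is perfect.

\begin{lem}\label{all}
Every $\Omega(\theta)$ is hypergeometric, and $W$ does not depend on $\theta$. The modules $\Omega|_{T_0}$ and $\Omega^Q|_{T_\infty}$ are multiplicity-free.
\end{lem}

\begin{proof}
In (E) the first statement holds by definition. In (S) and (U), formula \eqref{zu} gives
\[
\Tr(u\mid\Omega(\theta))-\dim\Omega(\theta)=(\Tr u-p^n)/c
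\]
for every $p$-element $u$. So the restrictions of the $\Omega(\theta)$ to a $p$-subgroup agree up to trivial summands. Each $\Omega(\theta)$ is therefore tame at $0$ and has Swan conductor $1$ at $\infty$, with a wild part of the same dimension. All but one of its irreducible constituents are then tame, hence of rank one. By hypothesis there are none of these, so $\Omega(\theta)$ is irreducible and (H2) applies. The last statement follows from (H1).
\end{proof}

\begin{prop}\label{infty}
In setting {\upshape(E)}, assume that $2\leq W<p^n$. Then in all three settings $\dim\Omega^Q=p^m$ and $W=(p^n-p^m)/c$ for some $0\leq m<n$. There is a character $\xi_\infty$ of $T_\infty$, with $\xi_\infty^2=1$ and with $\xi_\infty=1$ in {\upshape(U)}, such that the following hold.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $m=0$, then $\Omega^Q\cong\xi_\infty$.
\item If $m>0$, then $\Omega^Q\cong\xi_\infty\otimes(\reg_C-\one)$, where $C$ is a cyclic quotient of $T_\infty$ of order $p^m+1$ in which $Z$ embeds. Moreover $W$ is coprime to $(p^m+1)/c$.
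\end{enumerate}
\end{prop}

\begin{proof}
Write $T=T_\infty$. In steps (1)--(3) we find a totally isotropic subspace $X$ for which $\Omega^Q\cong\Omega_0$.

(1) If $\bar Q\neq1$, put $X_1=[N,Q]\cap N^Q$. This space is nonzero because $Q$ is a $p$-group, and totally isotropic because $N^Q=[N,Q]^\perp$. If $\bar Q=1$, then $1\neq Q\leq R$ and we are in (E). As $\Omega^Q\neq0$, the group $Q$ contains no nontrivial scalar. It is therefore abelian, and its image $X_1$ in $N$ is nonzero and totally isotropic. In both cases $X_1$ is $T$-stable and is fixed pointwise by $Q$. Let $X$ be an irreducible $T$-submodule of $X_1$. Then $Q$ acts on $Y$ by translations, and these form a $T$-submodule of $X^*$. So the action of $Q$ on $Y$ is either transitive or trivial.

(2) Suppose that it is transitive, with kernel $Q_1$. We are in (E), since otherwise $Q$ would preserve the unique fixed point of $Z$ on $Y$. The space $\Omega^{Q_1}$ is stable under $I(\infty)$, and its dimension is $|X|\dim\Omega^Q>\dim\Omega^Q$. Since $\Wild$ is irreducible, $\Omega^{Q_1}=\Omega$, so $Q_1=1$. Thus $Q\cong X^*$, and $\Omega|_Q$ is the sum of $\dim\Omega_0$ copies of the regular representation. By (H3), $\dim\Omega_0=1$. The projection $\Omega^Q\to\Omega_0$ is then an isomorphism of $T$-modules.

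(3) Suppose that $Q$ acts trivially on $Y$, and put $\Omega'=\bigoplus_{y\neq0}\Omega_y$. The group $Z$ acts freely on $Y\setminus\{0\}$, so its eigenspaces in $\Omega'$ are isomorphic as $Q$-modules. The wild part of each $\Omega(\theta)$ is irreducible, so it lies in $\Omega_0$ or in $\Omega'$. It follows that $Q$ acts trivially on one of $\Omega_0$ and $\Omega'$.

Assume that it acts trivially on $\Omega'$. If $|X|=2$, then $T$ fixes both points of $Y$, and we simply interchange their names. We show that $|X|>2$ is impossible. In that case, for $u\in Q$ and $r\in R_X$, the element $uru^{-1}r^{-1}\in R$ is the identity on a subspace of dimension greater than $p^n/2$. Its trace is nonzero, so it is a scalar, and hence equal to $1$. By Schur's lemma, $u$ acts on $\Omega_0$ by a scalar $\lambda(u)$. In (E) this forces $W=1$ by (H3), contrary to assumption. In (S) and (U), for $1\neq z\in Z$ we have $\Tr(zu)=\lambda(u)\Tr(z)$, because only $\Omega_0$ contributes to these traces. Then \eqref{zu} gives $\lambda=1$ and so $Q=1$, which is absurd.

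We may thus assume that $\Omega_0\subseteq\Omega^Q$, so that $\Omega^Q=\Omega_0\oplus\bigoplus_{y\neq0}\Omega_y^Q$. This $T$-module is multiplicity-free by Lemma \ref{all}. By Lemma \ref{mixed}(c) the second summand vanishes, and $\Omega^Q=\Omega_0$.

(4) Put $p^m=\dim\Omega_0$. The formula for $W$ follows from Lemma \ref{all}. Let $\xi_\infty$ be the character of Lemma \ref{sign}. It remains to prove (b), so let $m>0$. Then we are in case (3), and $W_0=(|X|-1)/c$.

For $y\neq0$, the $\theta$-eigenspace of $\bigoplus_{z\in Z}\Omega_{zy}$ is a $Q$-submodule of $\Wild$ of dimension $p^m$. It is thus one of the constituents in (H3), and $g_\infty^{W_0}$ preserves it. So $h=g_\infty^{W_0}z$ fixes $y$ for some $z\in Z$, and the spectrum of $h$ on $\Omega_y$ is a multiple of $\mu_{p^m+1}\setminus\{1\}$. By Lemma \ref{mixed}(a), the same holds on $\Omega_0$. Hence the image of $h$ in $\Sp(X^\perp/X)$ has order $p^m+1$.

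Apply Proposition \ref{tori} to the action of $\langle h\rangle$ on $\Omega_0$. We get $\prod(p^{a_i}+1)=p^m+1$ with $\sum a_i=m$, so $X^\perp/X$ is irreducible under $h$. It is then irreducible under $T$. Applying the proposition to $T$, we find that its image $C$ is cyclic of order $p^m+1$ and that $\Omega_0$ has the stated form. Finally $h$ generates $C$, so $g_\infty^{W_0}$ generates $C/Z$. Therefore $W_0$, and with it $W$, is coprime to $(p^m+1)/c$.
\end{proof}

We now put the two local monodromies together.

\begin{prop}\label{candidates}
In setting {\upshape(E)}, assume that $W\geq2$. Then either every $\Omega(\theta)$ is standard, or a twist of some $\Omega(\theta)$ has one of the following pairs $(\Delta^+,\Delta^-)$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $p$ is odd, $A=(p^n+1)/2$ and $B=(p^m+1)/2$ with $n>m\geq1$, and
\[
\Delta^+=[A]-[1],\qquad\Delta^-=[B,B/2]-[1,1/2].
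\]
\item $p$ is odd, $A=(p^a+1)/2$ and $B=(p^b+1)/2$ are coprime, $a,b\geq1$, and
\[
\Delta^+=[2AB]-[A]-[B]+[1],\qquad\Delta^-=[1,1/2].
\]
\item $p,A,B$ are as in {\upshape(ii)}, $F=(p^m+1)/2$ with $0<m<a+b$, $\alpha,\beta,\delta\in\XX_2$, and
\[
\Delta^+=[2AB]-[A,\alpha]-[B,\beta],\qquad\Delta^-=[F,F\delta]-[1,\delta].
\]
\item $p=2$, $t\geq2$, the numbers $A_i=2^{a_i}+1\geq3$ $(1\leq i\leq t)$ are pairwise coprime, and
\[
\Delta^+=\sum_{J\subseteq\{1,\dots,t\}}(-1)^{t-|J|}[A_J],\qquad\text{where }A_J=\prod_{i\in J}A_i.
\]
Moreover $\Delta^-=0$, or $\Delta^-=[2^m+1]-[1]$ with $m\geq1$, or $t\geq3$ and $\Delta^-=[1]$.
\end{enumerate}
In setting {\upshape(E)}, if {\upshape(iv)} does not hold, then the divisor is standard of type {\upshape(b)}, or of type {\upshape(c)} or {\upshape(d)} with $p=2$ and $c=1$, or is a translate of $[p^n+1]-2[1]$.
\end{prop}

\begin{proof}
Apply Proposition \ref{tori} and Lemma \ref{sign} (with $X=0$) to $T_0$, and call the resulting character $\xi_0$. The group $Z$ embeds in each $C_i$, and $(\prod C_i)/Z$ is cyclic, generated by $g_0$. We twist all the $\Omega(\theta)$ by the sign $\xi_0(g_0)$, and we let $\delta\in\XX_2$ correspond to $\xi_0(g_0)\xi_\infty(g_\infty)$. Then $\delta=0$ in (U) and also when $p=2$. The divisor $\Delta^+$ records the values at $g_0$ of the characters $\chi_1\cdots\chi_t$ of $\prod C_i$ which have all $\chi_i\neq\one$ and a prescribed restriction to $Z$.

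We use the following observation several times. Let a cyclic group of order $cA$ be generated by $Z$ and $g$. The values at $g$ of its characters with a given restriction to $Z$ form a divisor $[A,\alpha]$ with $c\alpha=0$, and $\alpha=0$ if $\one$ is among these characters. In particular, in the situation of Proposition \ref{infty}(b),
\begin{equation}\label{down}
\Delta^-=[F,\beta']-\epsilon'[1,\delta],\qquad F=(p^m+1)/c,\quad c\beta'=0,\quad\epsilon'\in\{0,1\},
\end{equation}
and $\beta'=F\delta$ if $\epsilon'=1$.

(1) Let $t=1$ and put $A=(p^n+1)/c$. Then $\Delta^+=[A,\alpha]-\epsilon[1]$, where $c\alpha=0$, $\epsilon\in\{0,1\}$, and $\alpha=0$ if $\epsilon=1$. In (E) we have $\epsilon=1$, and if $W=p^n$ we get type (b). In all other cases Proposition \ref{infty} applies.

Suppose that $m>0$. Then $W=A-F$, so $\epsilon=\epsilon'$ and $\gcd(A,F)=1$. The divisor is of type (c) unless $\epsilon=1$ and $\delta\neq0$. If $c=1$, then coprimality forces $p=2$ and so $\delta=0$. Hence the exception occurs only in (S), where it gives (i).

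Suppose that $m=0$. Then $c$ divides both $p^n+1$ and $p^n-1$. If $c=2$, then $W=A-1$, and $\Delta$ is $[A,\alpha]-[1]$ or $[A,\alpha]-[1,\delta]$. This is type (c) with $b=0$. If $c=1$, then $\Delta^-=[1,\delta]$ is disjoint from $[p^n+1]-[1]$, so $\delta=0$. Thus $\Delta=[p^n+1]-2[1]$, which is of type (a) because $[p^n]=[1]$.

(2) Let $t\geq2$ and $c=1$. The numbers $p^{a_i}+1$ are pairwise coprime, so $p=2$. By inclusion--exclusion, $\Delta^+$ is as in (iv). By Proposition \ref{infty}, $\Delta^-$ is $0$, $[1]$ or $[2^m+1]-[1]$. This is (iv), except when $t=2$ and $\Delta^-=[1]$, which is type (d).

(3) Let $t\geq2$ and $c>1$. For a prime $r\mid c$, the group $\prod C_i$ has $r$-rank $t$. It is generated by two elements, so $t=2$. Write $|C_1|=p^a+1=cA$ and $|C_2|=p^b+1=cB$, where $a+b=n$. Since $C_1/Z\times C_2/Z$ is cyclic, $\gcd(A,B)=1$. So $C_1\times C_2$ has exponent $cAB$. Its $cAB$ characters with a given restriction to $Z$ take distinct values at $g_0$, and these values therefore form the divisor $[cAB]$. By inclusion--exclusion,
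\[
\Delta^+=[cAB]-[A,\alpha]-[B,\beta]+\epsilon[1],\qquad c\alpha=c\beta=0.
\]
Here $\epsilon=1$ for exactly one $\theta$, for which $\alpha=\beta=0$, and $\epsilon=0$ otherwise.

If $m=0$, then $W=(p^n-1)/c=cAB-A-B$, so $\Delta^-=\epsilon[1,\delta]$. This gives type (d), or else (ii). If $m>0$, then $-1\equiv p^m\equiv p^ap^b\equiv1\pmod c$, so $c=2$. Choose $\theta$ with $\epsilon=0$. Then $\Delta^-$ has degree $(p^m-1)/2=F-1$, and \eqref{down} gives (iii).
\end{proof}

\section{Finiteness of the monodromy}

Kubert's function $V:\XX\to[0,1)$ is defined as follows. For $0\leq k<p^f-1$, the value $V(k/(p^f-1))$ is the sum of the base $p$ digits of $k$, divided by $f(p-1)$. Equivalently, $V(x)$ is the mean of the fractional parts of the numbers $p^jx$. It is subadditive. Put
\[
\varphi(x)=V(x)-\tfrac12\quad(x\neq0),\qquad\varphi(0)=0.
\]
The basic properties of $V$ in \cite[Section 13]{K-G2}, including the Hasse--Davenport relation, become
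\begin{equation}\label{phi}
|\varphi(x)|<\tfrac12,\qquad\varphi(-x)=-\varphi(x),\qquad\varphi(px)=\varphi(x),\qquad\sum_{Ay=x}\varphi(y)=\varphi(x).
\end{equation}
For a divisor $\Delta$ with coefficients $\Delta(\alpha)$, put $\varphi_\Delta(x)=\sum_\alpha\Delta(\alpha)\varphi(x-\alpha)$. This is additive in $\Delta$, and $\varphi_{[A,\alpha]}(x)=\varphi(Ax-\alpha)$.

\begin{lem}\label{Vtest}
Let $\Delta$ have positive degree and coefficients in $\{0,\pm1\}$. Then $\cH(\Delta)$ has finite monodromy if and only if, for every automorphism $\sigma$ of $\XX$, the function $\varphi_{\sigma\Delta}$ vanishes on the support of $\sigma\Delta$ and satisfies $|\varphi_{\sigma\Delta}|\leq1/2$ everywhere.
\end{lem}

\begin{proof}
By the $V$-test \cite[Proposition 13.2]{K-G2}, in the form \cite[Lemma 5.1]{Lee}, finiteness is equivalent to
\[
\sum_{\alpha\in\Delta^+}V(x-\sigma\alpha)+\sum_{\beta\in\Delta^-}V(\sigma\beta-x)\geq\frac{D+M-1}{2}\qquad\text{for all $\sigma$ and $x$}.
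\]
This says that $\varphi_{\sigma\Delta}(x)\geq0$ on the support of $\sigma\Delta$, and $\varphi_{\sigma\Delta}(x)\geq-1/2$ elsewhere. Replacing $(\sigma,x)$ by $(-\sigma,-x)$ changes the sign of $\varphi_{\sigma\Delta}(x)$.
\end{proof}

The next lemma is \cite[Lemma 5.2]{Lee} for arbitrary $p$.

\begin{lem}\label{basic}
Let $a\geq0$ and $w=(p^a+1)u$. Then $|\varphi(u)-\varphi(w)/2|\leq1/4$. If $w=0$, then $\varphi(u)=0$.
\end{lem}

\begin{proof}
If $w=0$, then $\varphi(u)=\varphi(p^au)=-\varphi(u)$. Otherwise $V(w)\leq2V(u)$ gives $\varphi(w)\leq2\varphi(u)+1/2$, and we apply this to both $u$ and $-u$.
\end{proof}

The standard sheaves are essentially those studied by Pink, Sawin, Katz and Tiep; see \cite{KT-Mon,KT-Weil,KT-SpU,KT-Book}. We give a uniform proof of their finiteness which covers all values of the parameters.

\begin{prop}\label{exist}
Every standard sheaf has finite monodromy.
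\end{prop}

\begin{proof}
Each of the four families is stable under $\Aut(\XX)$, so it suffices to check Lemma \ref{Vtest} for $\sigma=1$. In types (a), (c) and (d), put $u=Ax-\alpha$ and $v=Bx-\beta$.

In type (a), $\pm\varphi_\Delta(x)=\varphi(u)+\varphi(v)-\varphi(u+v)$. This vanishes when one of $u,v,u+v$ is zero. Otherwise it lies in $[-1/2,1/2]$, because $V$ is subadditive and $\varphi$ is odd. If two of $u,v,u+v$ vanish, then so does the third, so the coefficients of $\Delta$ lie in $\{0,\pm1\}$. This last condition is clear for the other types.

In type (b), put $w=(p^a+1)x$. Then $\varphi_\Delta(x)=\varphi(w)/2-(\varphi(x)-\varphi(w)/2)$. In types (c) and (d), put $w=cABx=(p^b+1)u=(p^a+1)v$. Then
\[
\varphi_\Delta(x)=\pm\bigl(\varphi(u)-\varphi(w)/2\bigr)-\bigl(\varphi(v)-\varphi(w)/2\bigr).
\]
In these three cases $w=0$ on the support of $\Delta$, and Lemma \ref{basic} gives both conditions.
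\end{proof}

We next show that the pairs (i)--(iv) of Proposition \ref{candidates} all fail the test.

\begin{lem}\label{no1}
A sheaf as in Proposition \ref{candidates}{\upshape(i)} has infinite monodromy.
\end{lem}

\begin{proof}
Take $x=1/(p^n-1)$ and $y=x+1/2=Ax$. Then $\varphi_\Delta(x)=2\varphi(y)-\varphi(x)-\varphi(By)$. Put $\kappa=1/(n(p-1))$. For $j\geq1$ the digit sum of $(p^j+1)/2$ is $j(p-1)/2+1$. Hence $\varphi(y)=\kappa$, while $\varphi(x)=\kappa-1/2$.

If $B$ is even, then $By=\frac{p^m+1}{2}x$. If $B$ is odd, then $By=p^m\cdot\frac{p^{n-m}+1}{2}x$. So $\varphi(By)=\kappa+j/(2n)-1/2$ with $j\in\{m,n-m\}$. We obtain $\varphi_\Delta(x)=1-j/(2n)>1/2$.
\end{proof}

The following proof uses the nonvanishing of generalized Bernoulli numbers, in the manner of Koblitz and Rohrlich \cite{KR}.

\begin{lem}\label{no2}
A sheaf as in Proposition \ref{candidates}{\upshape(ii)} or {\upshape(iii)} has infinite monodromy.
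\end{lem}

\begin{proof}
Suppose that the monodromy is finite, and put $L=2AB$. By Lemma \ref{basic}, $\varphi$ vanishes on the subgroups $\XX_{2A}$ and $\XX_{2B}$, both of which contain $1/2$. For $x\in\XX_L$ and $\alpha,\beta\in\XX_2$, we have $Ax-\alpha\in\XX_{2B}$ and $Bx-\beta\in\XX_{2A}$. So on $\XX_L$ the function $\varphi_\Delta(x)$ equals $\varphi(x)-\varphi(x+1/2)$ in case (ii), and $\varphi(x-\delta)-\varphi(F(x-\delta))$ in case (iii). These expressions vanish on $\XX_{2A}\cup\XX_{2B}$. All other points of $\XX_L$ occur in $\Delta^+$, so they vanish there too, by Lemma \ref{Vtest}. Hence for all $x\in\XX_L$,
\begin{equation}\label{inv}
\varphi(x+1/2)=\varphi(x)\ \text{ in case (ii)},\qquad\varphi(Fx)=\varphi(x)\ \text{ in case (iii)}.
\end{equation}

(1) As $A$ and $B$ are coprime, $a$ and $b$ have different $2$-parts. We have $p^j\equiv-1\pmod{p^a+1}$ only when $j$ is an odd multiple of $a$, and likewise for $b$. So $-1$ is nontrivial in $(\ZZ/L)^\times/\langle p\rangle$. The odd characters of this group therefore exist and generate its dual. Let $\chi$ be one of them, viewed as a primitive Dirichlet character of conductor $f$. Since $\chi(p)=1$, the description of $V$ as a mean gives
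\begin{equation}\label{bern}
\sum_{k\in(\ZZ/f)^\times}\chi(k)\varphi(k/f)=B_{1,\chi}\neq0.
\end{equation}
In particular $\varphi$ is not identically zero on $\XX_L$.

(2) Suppose that $\varphi|_{\XX_L}$ is invariant under translation by $1/r$ for a prime $r\mid L$. Then \eqref{phi} gives $\varphi(rx)=r\varphi(x)$ on $\XX_L$, which fails at a point where $|\varphi|$ is maximal. By \eqref{inv}, this rules out case (ii). It also shows that $\gcd(F,L)=1$ in case (iii).

(3) In case (iii), \eqref{inv} and \eqref{bern} now give $\chi(F)=1$ for all $\chi$ as in (1). So $F$ is a power of $p$ modulo $L$, and hence modulo $2A$. Write $m\equiv r$ or $m\equiv a+r\pmod{2a}$, with $0\leq r<a$. Since $p^{2a}\equiv1\pmod{4A}$, we have respectively
\[
F\equiv\frac{p^r+1}{2}\qquad\text{or}\qquad F\equiv A-\frac{p^r-1}{2}\pmod{2A}.
\]
Both right sides lie between $1$ and $A$. The residues of powers of $p$ in this range are $1,p,\dots,p^{a-1}$. The second right side exceeds $p^{a-1}$, and the first is a power of $p$ only for $r=0$. So $2a\mid m$. By symmetry $2b\mid m$, which contradicts $0<m<a+b$.
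\end{proof}

The averaging step in the next proof is taken from \cite[Lemma 5.6]{Lee}. An explicit test point replaces the induction and the computer calculation used in \cite{Lee}.

\begin{lem}\label{no3}
A sheaf as in Proposition \ref{candidates}{\upshape(iv)} has infinite monodromy.
\end{lem}

\begin{proof}
The divisor $\Delta^+$ consists of the points of $\XX_{A_1}\oplus\dots\oplus\XX_{A_t}$ all of whose components are nonzero. Since the $A_i$ are pairwise coprime, the $2$-adic valuations $e_i$ of the $a_i$ are distinct. Let $f=2^{1+\max e_i}$. Let $\mathcal{J}$ be the set of integers $0\leq j<f$ whose binary digits in the positions $e_1,\dots,e_t$ vanish, and put
\[
x=\frac{1}{2^f-1}\sum_{j\in\mathcal{J}}2^j.
\]
Subtracting $a_i$ changes the digit in position $e_i$ and no lower digit. Treating the $e_i$ in increasing order, we see that each residue modulo $f$ is uniquely of the form $j+\sum_{i\in J}a_i$, with $j\in\mathcal{J}$ and $J\subseteq\{1,\dots,t\}$. Hence $A_1\cdots A_tx=0$, and $V(A_Jx)=2^{|J|-t}$ for every proper subset $J$. So $x$ occurs in $\Delta^+$, and the binomial theorem gives
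\begin{equation}\label{tile}
\varphi_{\Delta^+}(x)=\varphi(x)=2^{-t}-\tfrac12.
\end{equation}
If $\Delta^-=0$, then $\varphi_\Delta(x)<0$. If $\Delta^-=[2^m+1]-[1]$, then
\[
\varphi_\Delta(x)=2^{1-t}-1-\varphi((2^m+1)x)<0.
\]
In both cases the test of Lemma \ref{Vtest} fails.

Now let $t\geq3$ and $\Delta^-=[1]$. Number the $A_i$ so that $A_1\geq5$. Let $\Delta'$ and $x'$ be the analogues of $\Delta^+$ and $x$ for $A_2,\dots,A_t$. Then $\varphi_\Delta(y)=\varphi_{\Delta'}(A_1y)-\varphi_{\Delta'}(y)-\varphi(y)$. By \eqref{phi}, coprimality and \eqref{tile},
\[
\sum_{A_1y=x'}\varphi_\Delta(y)=(A_1-1)\varphi_{\Delta'}(x')-\varphi(x')=(A_1-2)\left(2^{1-t}-\tfrac12\right)\leq-\tfrac34.
\]
All but one of the points $y$ in this sum occur in $\Delta^+$. If the monodromy were finite, the sum would be at least $-1/2$.
\end{proof}

Proposition \ref{candidates} and the last three lemmas give the following.

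\begin{crl}\label{weil}
In a Weil system with $W\geq2$, every $\Omega(\theta)$ is standard.\qed
\end{crl}

\section{The classification}

We begin with subgroups of $\Gamma$, for which no bound on the rank is needed. We return to the usual notation: $\Char(A,\chi)$ is the set of multiplicative characters whose $A$th power is $\chi$, and $\Char(A)=\Char(A,\one)$.

\begin{thm}\label{clifford}
Let $\cH$ be a hypergeometric sheaf of rank $p^n>1$ in characteristic $p$. Suppose that its geometric monodromy group $G$ normalizes $\CC^\times E$ for an irreducible extraspecial $p$-group $E$. Then $\cH$ is a twist of one of the following.
\begin{enumerate}[label={\upshape(\alph*)}]
\item $\Hyp(\Char(p^n+1)\setminus\{\one\};\emptyset)$.
\item $\Hyp(\Char(2^n+1)\setminus\{\one\};\Char(2^b+1)\setminus\{\one\})$, where $p=2$ and the integers $n>b\geq1$ have different $2$-parts.
\item $\Hyp((\Char(2^a+1)\setminus\{\one\})\cdot(\Char(2^b+1)\setminus\{\one\});\one)$, where $p=2$, $a+b=n$, and $a,b\geq1$ have different $2$-parts.
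\item $\Hyp(\Char(p^n+1)\setminus\{\one\};\one)$, or, for $p=2$, $\Hyp(\Char(5)\setminus\{\one\};\Char(3))$.
\end{enumerate}
If $G$ contains $E$, then {\upshape(d)} does not occur.
\end{thm}

\begin{proof}
The group $G$ is finite modulo scalars and has finite determinant, so it is finite. Since $\XX$ is divisible, we can twist $\cH$ so that its determinant has $p$-power order. We then have a Weil system in setting (E). If $W\geq2$, the list follows from Proposition \ref{candidates} and Lemma \ref{no3}.

Let $W=1$. Then $Q$ contains an element of trace $D-1+\zeta$, where $\zeta$ has order $p$. By \eqref{trace}, $|D-1+\zeta|^2$ is zero or a power of $p$. Rationality forces $p\leq3$. The number is $(D-2)^2$ for $p=2$ and $D^2-3D+3$ for $p=3$, so $D$ is $2$, $4$ or $3$. By Proposition \ref{tori} and $\det g_0=1$, the divisor $\Delta^+$ is respectively $[3]-[1]$, $[5]-[1]$ or $[4]-[1,1/2]$. The $p'$-element $g_\infty$ has determinant $1$, so it has the same order as its image in $\Sp_2(2)$, $\Sp_4(2)$ or $\Sp_2(3)$. This order divides $3$ in the first case, $3$ or $5$ in the second, and $4$ in the third. But $\Delta^-$ consists of $D-1$ distinct points outside $\Delta^+$. So $\Delta^-=[1]$ if $D=2$, $\Delta^-=[3]$ if $D=4$, and $D=3$ is impossible. Both remaining sheaves are listed in (d).

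The divisors in (d) are $[p^n+1]-[p^n]-[1]$ and $[5]-[3]-[2]$. By (H2) and the computation in Lemma \ref{belyi}, they belong to the deleted permutation sheaves of the covers $1/(x^{p^n}(1-x))$ and $1/(x^3(1-x)^2)$. The monodromy group of a twist of such a sheaf lies in the product of $\mathsf{S}_{D+1}$ and a $p'$-group of scalars. It contains no scalar of order $p$, so it does not contain $E$.
\end{proof}

For linear and unitary groups we need to control outer automorphisms. The case $\nu\geq3$ of the next lemma is treated in \cite[Section 8]{KT-Mon}. We include a short proof for our range of dimensions.

\begin{lem}\label{outer}
In Theorem \ref{KT}, let $W\geq2$. Suppose that $S=\PSL_\nu(q)$ or $\PSU_\nu(q)$ with $\nu\geq3$, as in case {\upshape(d)}, or that $S=\PSL_2(q)$, $\nu=2$ and $D\geq q-1$. Then $G/\ZB(G)$ lies in $\PGL_\nu(q)$ in the linear cases and in $\PGU_\nu(q)$ in the unitary case.
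\end{lem}

\begin{proof}
Let $\Lambda=\{\pm p^i\mid i\in\ZZ\}$ act on $\GL_\nu(\overline{\FF_p})$, where $p$ acts by the Frobenius map on entries and $-1$ by the inverse transpose. For $\nu=2$ we omit the minus signs. Put $\epsilon=1$ in the linear case and $\epsilon=-1$ in the unitary case. Then $\GL^\epsilon_\nu(q)$ is the fixed group of $\epsilon q$, and $\Aut(S)=\PGL^\epsilon_\nu(q)\rtimes\Lambda/\langle\epsilon q\rangle$.

A character of $\Lambda/\langle\epsilon q\rangle$ gives a rank one sheaf which is tame at $0$ and has slope at most $1/2$ at $\infty$, so is tame. Hence the image of $G$ in this abelian group is generated by $g_0$, and its order $d$ is prime to $p$. Assume that $d>1$, and let $\Lambda'\leq\Lambda$ be the preimage of this image.

Lift the class of $g_0$ to $\GL^\epsilon_\nu(q)\rtimes\Lambda/\langle\epsilon q\rangle$, and let $s$ be the $d$th power of the lift. Then $s\in\GL_\nu^\epsilon(q)$ is semisimple and commutes with the lift. So its set of eigenvalues is stable under $\lambda\mapsto\lambda^k$ for all $k\in\Lambda'$. Since $g_0$ has simple spectrum, $D\leq d\cdot\bar{\mathsf{o}}(s)$, where $\bar{\mathsf{o}}(s)$ is the order of $s$ modulo scalars.

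(1) Let $\nu=2$ and write $q=q_0^d$. The characteristic polynomial of $s$ has coefficients in $\FF_{q_0}$, so $q_0^d-1\leq D\leq d(q_0+1)$. This forces $D\leq9$, a contradiction. From now on $\nu\geq3$, so that $D\geq(q^\nu-q)/(q+1)\geq q^{\nu-2}(q-1)$.

(2) Suppose that $-1\notin\Lambda'$. Then $\Lambda'=\langle\eta q_0\rangle$, with $\eta=\pm1$ and $q_0^d=q$. An orbit of $k$ eigenvalues consists of elements of order dividing $q_0^k-\eta^k$. For $\eta=-1$ these numbers are all divisible by $q_0+1$, with quotient at most $q_0^{k-1}$. For either sign we obtain $D\leq d(q_0+1)q_0^{\nu-1}$. If $d\geq3$, this gives $q_0^{d-2}(q_0^d-1)\leq d(q_0+1)$, which is false. If $d=2$, then $q_0\geq3$ and $\epsilon=1$. So $D>q^{\nu-1}$ and $q_0^2<2(q_0+1)$, which is also false.

(3) Suppose that $-1\in\Lambda'$. Then $d=2k$, $p$ is odd, and $\Lambda'=\langle-1,q_1\rangle$ with $q_1^k=q$. An orbit of eigenvalues other than $\{1\}$ and $\{-1\}$ has even length $2j$, and its elements have order dividing one of the even numbers $q_1^j\pm1$. Since $(q_1^j+1)/2\leq\frac23q_1^j$, the order of $s$ is at most $\frac43q_1^{\lfloor\nu/2\rfloor}$. Therefore
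\[
q^{\nu-2}(q-1)\leq D\leq\tfrac83kq_1^{\lfloor\nu/2\rfloor}\leq\tfrac83q^{\lfloor\nu/2\rfloor}.
\]
This forces $q=3$ and $\nu\leq4$, and then $D\leq24$, a contradiction.
\end{proof}

We can now prove the main theorem. In its statement, unions are taken with multiplicity, and characters which appear both upstairs and downstairs are to be cancelled in pairs.

\begin{thm}\label{main}
Let $\cH$ be an irreducible hypergeometric sheaf of type $(D,M)$ in characteristic $p$, with $D>M$ and $D\geq29$, which is not Kummer induced. Its geometric monodromy group is finite if and only if $\cH$ is standard, that is, a twist of one of the following sheaves.
\begin{enumerate}[label={\upshape(\alph*)}]
\item For positive integers $A,B$ with $p\nmid A$, and arbitrary characters $\chi,\rho$:
\begin{align*}
&\Hyp(\Char(A,\chi)\sqcup\Char(B,\rho);\Char(A+B,\chi\rho))&&\text{if }p\mid A+B,\\
&\Hyp(\Char(A+B,\chi\rho);\Char(A,\chi)\sqcup\Char(B,\rho))&&\text{if }p\mid B.
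\end{align*}
\item $\Hyp(\Char(p^a+1)\setminus\{\one\};\emptyset)$, with $a\geq1$.
\item $\Hyp(\Char(A,\chi);\Char(B,\rho))$, with $a>b\geq0$, and $b\geq1$ if $p=2$.
\item $\Hyp(\Char(cAB);\Char(A,\chi)\sqcup\Char(B,\rho))$, with $a,b\geq1$.
\end{enumerate}
In {\upshape(c)} and {\upshape(d)}, $c=\gcd(p^a+1,p^b+1)$, $A=(p^a+1)/c$, $B=(p^b+1)/c$ and $\chi^c=\rho^c=\one$.
\end{thm}

\begin{proof}
One direction is Proposition \ref{exist}. For the other, suppose that the geometric monodromy group $G$ is finite. By Lemma \ref{belyi} we may assume that $\cH$ is primitive, so Theorem \ref{KT} applies.

(1) Suppose that $W=1$. The nontrivial elements of $Q$ are complex reflections. So the reflections in $G$ generate a noncentral normal subgroup $G_1\geq Q$, which is irreducible. By \cite{ST}, $G_1$ is either $\mathsf{S}_{D+1}$ in its deleted permutation representation or an imprimitive group $G(r,s,D)$. In the latter case the diagonal subgroup is the largest solvable normal subgroup of $G_1$. It would be a noncentral abelian normal subgroup of $G$, which is impossible. So $G_1=\mathsf{S}_{D+1}$, and $G=\ZB(G)\times G_1$ because $G_1$ is complete. The projection to $\ZB(G)$ kills $Q$, so it is a tame character. Lemma \ref{belyi} now applies to a twist of $\cH$.

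From now on $W\geq2$. If $G$ is an extraspecial normalizer, then $\cH$ is standard by Theorem \ref{clifford}. We go through the cases (a)--(d) of Theorem \ref{KT}. The layer of $G$ is irreducible, so by Schur's lemma an element of $\PGL_D(\CC)$ which normalizes it is determined by the automorphism it induces on $S$.

(2) Consider the basic spin module of $\mathsf{S}_{12}$. Since $g_0$ is a $p'$-element, $p\geq7$. The determinant of $\cH$ is tame and $p\nmid D$, so $Q$ contains no nontrivial scalar. Thus $Q$ embeds in $\mathsf{S}_{12}$, and $|Q|=p\in\{7,11\}$. By (H3), $W\leq p-1\leq10$. The trace of a generator of $Q$ then has absolute value at least $32-2W\geq12$. But the basic spin character has absolute value $4$ on $7$-cycles and $1$ on $11$-cycles. So this case does not occur.

(3) Consider case (a), the groups $\SL_\nu(q)$ in case (d), and $\PSL_2(q)$ with $D\in\{q,q+1\}$. In the linear cases $G/\ZB(G)\leq\PGL_\nu(q)$ by Lemma \ref{outer}. The modules of dimension $(q^\nu-1)/(q-1)$ extend to monomial modules of $\GL_\nu(q)$, so they are excluded by primitivity. In the remaining cases $\cH$ is projectively equivalent to a representation of $\pi$ through the deleted permutation module of $\mathsf{S}_{D+1}$ or $\PGL_\nu(q)$. Lemmas \ref{twist} and \ref{belyi} show that $\cH$ is standard.

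(4) Consider $S=\PSp_{2\nu}(q)$ with $q$ odd, $\nu\geq1$ and $D=(q^\nu\pm1)/2$. Take setting (S), with $N=\FF_q^{2\nu}$ carrying the trace to $\FF_p$ of its symplectic form. The normalizer of $\Sp_{2\nu}(q)$ in $K$ induces all inner and field automorphisms of $S$. These form a subgroup of index $2$ in $\Aut(S)$. The other automorphisms interchange the two Weil modules of dimension $D$, so they are not induced by $G$. We can therefore identify the space of $\cH$ with some $\Omega(\theta)$ in such a way that the image of $G$ in $\PGL(\Omega(\theta))$ lies in $K/Z$.

The cases left are $S=\PSU_\nu(q)$ with $\nu\geq3$, and $S=\PSL_2(q)$ with $D=q-1$. For these we take setting (U). In the second case $\nu=2$ and $\PGL_2(q)\cong\PGU_2(q)$, and the irreducible modules of dimension $q-1$ of $\SL_2(q)\cong\SU_2(q)$ are the $\Omega(\theta)$ with $\theta^2\neq\one$. By Lemma \ref{outer}, the image of $G$ again lies in $K/Z\leq\PGL(\Omega(\theta))$.

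The group $\pi$ has cohomological dimension at most $1$, so in both settings the map $\pi\to K/Z$ lifts to $\rho:\pi\to K$. By Lemma \ref{twist}, the resulting sheaf $\Omega(\theta)$ is a twist of $\cH$. The image of $\rho$ contains the perfect group $\Sp_{2\nu}(q)$ or $\SU_\nu(q)$, which has no one-dimensional constituent in $\Omega$. So $\rho$ is a Weil system, and $\cH$ is standard by Corollary \ref{weil}.
\end{proof}

\begin{crl}\label{finite}
There is a finite set $\mathcal{E}$ of pairs $(p,\cH_0)$, where $\cH_0$ is a hypergeometric sheaf of rank at most $28$ in characteristic $p$, with the following property. A hypergeometric sheaf with $D>M$ in any characteristic $p$ has finite monodromy if and only if it is obtained by twisting and Kummer induction from a sheaf of rank one, a standard sheaf, or a member of $\mathcal{E}$.
\end{crl}

\begin{proof}
Consider the nonstandard sheaves of rank $D\geq2$ with finite monodromy which are not Kummer induced. We must show that there are finitely many up to twist. Such a sheaf has $D\leq28$ by Theorem \ref{main}, and it is primitive by Lemma \ref{belyi}. Its abelian normal subgroups are thus central, and Jordan's theorem bounds $|G/\ZB(G)|$ by an absolute constant. By (H1) and (H3), $Q$ is not scalar, so $p$ is bounded. After a twist, $g_0$ and $g_\infty$ have determinant $1$, so their orders divide $D\,|G/\ZB(G)|$. This leaves finitely many divisors.
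\end{proof}

\begin{rmk}
The bound $29$ in Theorem \ref{main} cannot be lowered, because of the hypergeometric sheaf of rank $28$ in characteristic $5$ with monodromy group $2.\mathrm{Ru}$ constructed in \cite{KRLT-Spor}. This group has no proper subgroup of index at most $29$. The sheaf is therefore primitive and is not a twist of a deleted permutation sheaf, so it is not of type (a). For $p=5$, no sheaf of type (b), (c) or (d) has rank $28$.
\end{rmk}

\end{document}
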